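# Minimum conductivity in two dimensions and dissipation at quantum Hall transitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider non-interacting electrons in two dimensions with independent disorder, on a lattice or in the continuum, with or without a magnetic field. We prove a dichotomy at every energy. Either dynamical localization holds and the Kubo conductivity vanishes, or the conductivity exceeds a constant $\sigma_*>0$ on a set of frequencies of positive lower logarithmic density at zero. For models with a bounded density of states, $\sigma_*$ is an absolute constant. Consequently the longitudinal conductivity obeys this universal bound at integer quantum Hall transitions. In particular, it does so in every band of the random Landau Hamiltonian with disjoint bands.

## 1. Introduction

The longitudinal conductivity vanishes on Hall plateaus and has a peak of order $e^2/h$ between them. This peak is expected to survive disorder [HHB]. That expectation is a case of an older prediction of Mott [M] and Licciardello–Thouless [LT]: a two-dimensional system is either an Anderson insulator or has conductivity at least a fixed multiple of $e^2/h$.

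**Known results without disorder.** Marcelli, Pigozzi and Porta [MPP] computed the longitudinal conductivity at Hall transitions of periodic models with conical band crossings. They find $1/16$ per isotropic cone, in units $e=\hbar=1$. See also [CFLS], [GMP] for weak interactions, and [FMG] for the full conductivity matrix. These works rely on translation invariance.

**Known results with disorder.** Bellissard, van Elst and Schulz-Baldes [BES] and Aizenman and Graf [AG] proved that a localization length diverges between plateaus. Germinet, Klein and Schenker [GKS1, GKS2], using [GK], proved dynamical delocalization in each Landau band: time-averaged moments of order $p>24$ grow at least like $T^{p/4-6}$. Panati, Rojas-Molina and Rossi [PRR] obtained the corresponding results for Chern insulators.

None of these results bounds the conductivity from below, since it is a second-moment quantity. The known estimates on it are upper bounds; see [FS, AG, KLM]. To my knowledge, it was open whether the conductivity could vanish at a disordered plateau transition.

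A recent preprint [O] on pure point spectrum for the planar Anderson model contains a related step. It passes from the vanishing of an auxiliary scattering energy to a fixed-energy Green function bound. It treats the non-magnetic model with uniform site law and does not claim dynamical localization. We do not use it.

**New results.** Theorem 1 is a minimum conductivity theorem. Its constant does not depend on the lattice, the hopping, the magnetic field or the disorder strength. Theorem 2 applies it to Hall transitions.

We do not prove that the dc limit exists, or that the bound holds at every small frequency. If the limit exists, it obeys the bound. The constant is effective but far below the expected physical value.

**Method.** We study powers $B^t$ of the energy filter $B=(1+(H-\mu)^2)^{-1}$, which select a window of width $t^{-1/2}$. To each power we attach a length that measures both its range and its dependence on distant disorder.

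A particle crossing two separated annuli must either make one long jump or make shorter jumps in both annuli. In the second case the two crossings are almost independent. In two dimensions, the conductivity bounds the cost of one crossing uniformly in the length scale. Small conductivity therefore makes the length grow like a very small power of $t$, and this forces localization.

The use of two independent bad regions comes from multiscale analysis [FS, vDK]. The principle that slow transport implies localization is due to Germinet and Klein [GK].

## 2. Setting and results

Let $\Gamma\subset\mathbb R^2$ be a lattice with fundamental parallelogram $F$. The Hilbert space is $\ell^2(\Gamma;\mathbb C^\nu)$ or $L^2(\mathbb R^2)$, with position operator $X=(X_1,X_2)$. Distances are in the maximum norm, and $\langle x\rangle=1+|x|$. Put
$$Q_r(x)=x+[-r,r)^2,\qquad \chi_S=1_S(X),\qquad \chi_x=\chi_{Q_1(x)}.$$

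Let $\omega=(\omega_\gamma)_{\gamma\in\Gamma}$ be i.i.d. Let $H=H_\omega$ be a measurable family of self-adjoint operators, uniformly bounded below and covariant under (magnetic) translations by $\Gamma$. For covariant operators write
$$\mathcal T(W)=|F|^{-1}\,\mathbb E\operatorname{Tr}\chi_FW\chi_F,\qquad \|W\|_2^2=\mathcal T(W^*W).$$
See [BGKS] for this trace and the Hilbert space $L^2(\mathcal T)$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm.

Fix an energy $\mu$. We make two assumptions.

**(H1) Locality.** Let $R_\omega=(H_\omega-E-i)^{-1}$. Uniformly in $\omega,x,y$, and in $E$ in bounded sets,
$$\|\chi_xR_\omega\|_{\rm HS}\le C,\qquad \|\chi_xR_\omega\chi_y\|\le Ce^{-c|x-y|}.$$
With the same uniformity, if $\omega=\omega'$ on $Q_r(x)$, then
$$\|\chi_x(R_\omega-R_{\omega'})\|+\|(R_\omega-R_{\omega'})\chi_x\|\le Ce^{-cr}.$$

**(H2) Density of states.** For some $\alpha\in(0,1]$, we have $\mathcal T(1_I(H))\le C|I|^\alpha$ for all intervals $I$ in a neighbourhood of $\mu$.

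The main examples are these.

- **(A) Lattice models.** A (magnetically) periodic operator on $\ell^2(\Gamma;\mathbb C^\nu)$ with exponentially decaying hopping, plus a diagonal i.i.d. potential. This includes the disordered Haldane and Hofstadter models.
- **(B) The random Landau Hamiltonian.** $H=(-i\nabla-\mathbf a)^2+V_\omega$, with constant field $\beta>0$ and $V_\omega=\sum_{\gamma\in\mathbb Z^2}\omega_\gamma u(\cdot-\gamma)$. Here $u$ is bounded and compactly supported, and $u\ge c1_F$ with $c>0$.

In both examples the random variables have a bounded, compactly supported density. Then (H1) follows from the Combes–Thomas estimate, the resolvent identity and, for (B), the diamagnetic inequality. Assumption (H2) holds with $\alpha=1$ by Wegner's estimate [W, HLMW].

### Conductivity

The current $J_j=i[H,X_j]$ is defined as a form by
$$(H-i)^{-1}J_j(H-i)^{-1}=i[X_j,(H-i)^{-1}].$$
The right side is bounded by (H1). The current–current measure is the positive measure on $\mathbb R^2$ given by
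$$m(I\times I')=\sum_j\|1_I(H)J_j1_{I'}(H)\|_2^2 .$$

Let $I_\eta=[\mu-\eta,\mu+\eta]$ and $\Pi=1_{I_\eta}(H)$. In the Kubo–Greenwood formula $\pi\mathcal T(J_j\delta(H-\mu)J_k\delta(H-\mu))$, replace $\delta(H-\mu)$ by $\Pi/2\eta$. This gives
$$\sigma_{jk}(\eta)=\frac{\pi}{4\eta^2}\operatorname{Re}\mathcal T(\Pi J_j\Pi J_k\Pi),\qquad
\sigma(\eta)=\frac{\sigma_{11}+\sigma_{22}}2=\frac{\pi}{8\eta^2}\,m(I_\eta\times I_\eta).$$
Other standard regularizations are treated in Corollary 3.

**Theorem 1 (minimum conductivity).** For each $\alpha\in(0,1]$ there is $\sigma_*>0$, depending only on $\alpha$, such that under (H1) and (H2) exactly one of the following holds.

**(L)** There is a bounded interval $U$, with $\mu$ in its interior, such that for every $N$
$$\mathbb E\sup_{|f|\le1}\|\chi_xf(H)1_U(H)\chi_y\|\le C_N\langle x-y\rangle^{-N}.$$
The supremum is over Borel functions. In this case the spectrum in $U$ is almost surely pure point, and $\sigma(\eta)\to0$ as $\eta\downarrow0$.

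**(C)** The conductivity is at least $\sigma_*$ on a positive fraction of all scales:
$$\liminf_{\eta\downarrow0}\frac1{\log(1/\eta)}\int_\eta^1 1\{\sigma(y)\ge\sigma_*\}\,\frac{dy}{y}\ \ge\ \frac{\alpha}{20}.$$

Under (L), the Fermi projection $\mathsf P=1_{(-\infty,\mu]}(H)$ has a Hall conductance
$$\sigma_H=2\pi i\,\mathcal T\big(\mathsf P[[X_1,\mathsf P],[X_2,\mathsf P]]\big).$$

**Theorem 2 (Hall transitions).** Let $H^\theta$, $\theta\in[0,1]$, be a family of models of type (A) or (B), with the same probability space and translations. Assume that (H1) and (H2) hold uniformly in $\theta$, with $\alpha=1$. Assume that $H^\theta_\omega-H^0_\omega$ is bounded and norm continuous in $\theta$, uniformly in $\omega$.

Suppose $H^0$ and $H^1$ satisfy (L) at $\mu$, for instance because $\mu$ lies in a spectral gap, and have different Hall conductances. Then (C) holds for some $\theta\in(0,1)$, with the absolute constant $\sigma_*$ of Theorem 1.

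In particular, if $|V_\omega|\le v<\beta$ in model (B), then every Landau band $[(2n-1)\beta-v,(2n-1)\beta+v]$, $n\ge1$, contains an energy at which (C) holds.

The parameter $\theta$ may be the Fermi energy, a mass term or the disorder strength.

Two other common definitions of the conductivity are
$$\sigma^{G}(\eta)=\frac{\eta^2}{2\pi}\sum_j\|[X_j,(H-\mu-i\eta)^{-1}]\|_2^2,$$
$$\sigma^{K}(\eta)=\frac12\iint\frac{\eta}{\eta^2+(E-E')^2}\,\frac{f(E')-f(E)}{E-E'}\,dm .$$
The first is the second moment of the Green function. The second is Kubo's formula with adiabatic rate $\eta$ and occupation function $f$. On the diagonal the quotient means $-f'(E)$.

We allow two choices of $f$. One is the Fermi function at temperature $\eta$ and chemical potential $\mu$. The other decreases linearly from $1$ to $0$ across $I_\eta$. The latter gives the zero-temperature conductivity of [MPP], averaged over Fermi energies in $I_\eta$.

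**Corollary 3.** Suppose (L) fails at $\mu$.

1. Statement (C) holds for $\sigma^G$ and $\sigma^K$, with $\sigma_*/25$ in place of $\sigma_*$.
2. If the matrix $(\sigma_{jk}(\eta))$ has a finite limit $\sigma^{\rm dc}$, then $\sqrt{\det\sigma^{\rm dc}}\ge\sigma_*$. In particular, the system conducts in every direction.

The determinant is the right quantity in part 2. By the formula of [MPP], a single diagonal entry can be arbitrarily small for an anisotropic cone.

## 3. Preliminaries

Constants $C$ may depend on the model and on the parameters $M,A$ introduced below. They are uniform for energies $E$ near $\mu$. They will not enter $\sigma_*$.

Let $W$ be covariant and $r\ge\operatorname{diam}F$. Covering $Q_r(x)$ by cells gives
$$\mathbb E\|\chi_{Q_r(x)}W\|_{\rm HS}^2\le16r^2\|W\|_2^2. \tag{1}$$

Call $f$ *smooth* if it is a $C^\infty$ function of $(E+i)/(E-i)$ on the unit circle. This class contains $C_c^\infty(\mathbb R)$ and all rational functions bounded on $\mathbb R$.

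By (H1), the unitary $\mathcal U=1+2i(H-i)^{-1}$ satisfies $\|e^{a\cdot X}\mathcal U^{\pm1}e^{-a\cdot X}\|\le C$ for small $a\in\mathbb R^2$. Hence $\|\chi_x\mathcal U^n\chi_y\|\le\min(1,C^{|n|+1}e^{-c'|x-y|})$. Summing the Fourier series of a smooth $f$ gives
$$\|\chi_xf(H)\chi_y\|\le C_{f,N}\langle x-y\rangle^{-N}\quad\text{for all }N. \tag{2}$$

In particular, $[X_j,f(H)]$ is bounded. For bounded Borel $g$ we have the divided difference formula
$$\sum_j\|g(H)[X_j,f(H)]g(H)\|_2^2=\iint|g(E)g(E')|^2\left|\frac{f(E)-f(E')}{E-E'}\right|^2dm. \tag{3}$$
Indeed, left and right multiplication by $H$ commute on $L^2(\mathcal T)$. In their joint spectral representation, $i[f(H),X_j]$ is $J_j$ times the divided difference of $f$. This follows from the Leibniz rule when $f(H)=\mathcal U^n$, and by summation in general.

Define
$$b_E(\lambda)=\frac1{1+(\lambda-E)^2},\qquad B_E=b_E(H)=\operatorname{Im}(H-E-i)^{-1}.$$
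By (H1), $\mathcal T(B_E)\le C$. So $\mathcal T(1_{I_u}(H))\le C(1+u^2)$. Also $\|1_{I_u}(H)J_j1_{I_u}(H)\|\le C(1+u^2)$. Therefore
$$m(I_u\times I_u)\le C(1+u^2)^3. \tag{4}$$

Finally, for $t\ge1$,
$$\|B_E^t\|_2^2\le Ct^{-\alpha/2}. \tag{5}$$
To see this, split a neighbourhood of $\mu$ into intervals of length $t^{-1/2}$. Use (H2) and $b_E(\lambda)^t\le(1+t(\lambda-E)^2)^{-1}$ there, and use $b_E^{2t}\le e^{-ct}b_E$ elsewhere.

## 4. The renormalization step

Let $\tilde\omega$ be an independent copy of $\omega$. For $S\subset\mathbb R^2$, let $\omega^S$ equal $\omega$ on $S$ and $\tilde\omega$ off $S$. Write $Z^S=Z(\omega^S)$.

The configurations $\omega^S$ and $\omega^{S^c}$ are independent, and each has the law of $\omega$. So if $0\le Z_1,Z_2\le K$, then
$$\mathbb E Z_1Z_2\le\mathbb EZ_1\,\mathbb EZ_2+K\,\mathbb E|Z_1-Z_1^S|+K\,\mathbb E|Z_2-Z_2^{S^c}|. \tag{6}$$

For a random self-adjoint contraction $Y$, define
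$$e(Y,r)=\sup_x\mathbb E\|\chi_{Q_r(x)}Y\chi_{Q_{2r}(x)^c}\|+\sup_x\sup_{S\supset Q_{2r}(x)}\mathbb E\|\chi_{Q_r(x)}(Y-Y^S)\|,$$
$$\ell_A(Y)=\sup_{r>0}r\,e(Y,r)^{1/A},\qquad
\kappa(Y,r)=\frac1r\sup_x\sum_j\mathbb E\|\chi_{Q_r(x)}[X_j,Y]\chi_{Q_r(x)}\|.$$
Thus $e\le3$, and $\ell_A(Y)\le\ell$ means that $e(Y,r)\le(\ell/r)^A$ for all $r$.

We need a covering estimate. Suppose $\ell_A(Y)\le\ell$, $V\subset Q_L(x)$, and $\operatorname{dist}(V,S^c)\ge\rho$, where $0<\rho\le L$. Then
$$\max\big\{\mathbb E\|\chi_VY\chi_{S^c}\|,\ \mathbb E\|\chi_V(Y-Y^S)\|\big\}\le16(L/\rho)^2(3\ell/\rho)^A. \tag{7}$$
Indeed, $V$ is covered by at most $16(L/\rho)^2$ squares $Q_{\rho/3}(z)$ that meet it, and each has $Q_{2\rho/3}(z)\subset S$.

Call a pair of integers $(M,A)$ *admissible* if $M\ge36$ and $2^A\ge2^{19}M^6$.

**Lemma 4.** Let $(M,A)$ be admissible and $\ell_A(Y)\le\ell$.

(a) We always have $\ell_A(Y^M)\le36M\ell$.

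(b) If $\kappa(Y,r)\le M^{-A}$ for all $r\ge\ell$, then $\ell_A(Y^M)\le36\ell$.

*Proof.* Fix $x$ and $r$. Put $\rho=r/6$, $r_i=r+i\rho$, $P(s)=\chi_{Q_s(x)}$ and $P_i=P(r_i)$, for $0\le i\le6$. Let
$$\varepsilon=2304\,(18\ell/r)^A,\qquad\bar\kappa=\min\{1,\kappa(Y,2r)\}.$$
The number $\varepsilon$ is the right side of (7) for $L=2r$. We first estimate $T_n=\|P_0Y^n(1-P_5)\|$ for $0\le n\le M$.

*Step 1: two crossings.* For radii $s_0\le\dots\le s_M$, decomposition at the first exit gives
$$P(s_0)Y^n(1-P(s_M))=\sum_{i=1}^nP(s_0)YP(s_1)\cdots P(s_{i-1})\,Y(1-P(s_i))\,Y^{n-i}(1-P(s_M)). \tag{8}$$
Take $s_i=r_0+i\rho/M$ and $s_i'=r_4+i\rho/M$. Define
$$Z_1=\sum_{i=1}^M\|P(s_{i-1})Y(P_2-P(s_i))\|,\qquad Z_2=\sum_{i=1}^M\|(P(s'_{i-1})-P_3)Y(1-P(s_i'))\|,$$
$$L_1=\|P_1Y(1-P_2)\|,\qquad L_2=\|P_3Y(1-P_4)\|.$$
Then $Z_1,Z_2\le M$. By (7), $\mathbb EL_1,\mathbb EL_2\le\varepsilon$.

Formula (8) with the radii $s_i'$ gives $\|P_4Y^n(1-P_5)\|\le Z_2+ML_2$ for every $0\le n\le M$.

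Now use (8) with the radii $s_i$, multiplied on the right by $1-P_5$. Split
$$1-P(s_i)=(1-P_2)+(P_2-P(s_i)).$$
For the second part, use $P_2\le P_4$ and the preceding bound. We obtain
$$T_n\le ML_1+Z_1(Z_2+ML_2)\le ML_1+M^2L_2+Z_1Z_2 .$$

*Step 2: decoupling.* Let $S=Q_{r_2}(x)$. By the triangle inequality,
$$|Z_1-Z_1^S|\le M\|P_1(Y-Y^S)\|,\qquad|Z_2-Z_2^{S^c}|\le M\|(P_5-P_3)(Y-Y^{S^c})\|.$$
Both have expectation at most $M\varepsilon$, by (7). Hence (6) gives
$$\mathbb ET_n\le4M^2\varepsilon+\mathbb EZ_1\,\mathbb EZ_2 .$$

*Step 3: the two factors.* By (7) with $\rho/M$ in place of $\rho$, we have $\mathbb EZ_2\le M^{A+3}\varepsilon$.

For $Z_1$, split $Q_{r_2}(x)\setminus Q_{s_i}(x)$ into four sets $V$, two for each coordinate $j$. Each lies on one side of $Q_{s_{i-1}}(x)$ in coordinate $j$, at distance at least $\rho/M$. For $W=P(s_{i-1})Y\chi_V$ and the appropriate choice of signs,
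$$W=\mp\int_0^\infty e^{\pm uX_j}[X_j,W]e^{\mp uX_j}\,du .$$
The integrand has norm at most $e^{-u\rho/M}\|P_6[X_j,Y]P_6\|$. Summing over $V$ and $i$ gives
$$\mathbb EZ_1\le M\cdot\frac{2M}{\rho}\cdot2r\,\kappa(Y,2r)=24M^2\kappa(Y,2r).$$
Since also $Z_1\le M$, we have $\mathbb EZ_1\le24M^2\bar\kappa$. Therefore
$$\mathbb ET_n\le24M^5\varepsilon\,(1+M^A\bar\kappa).$$

*Step 4: conclusion.* The quantity $T_M$ bounds $\|P_0Y^M(1-P_6)\|$. For $S\supset Q_{2r}(x)$, telescoping gives
$$\|P_0(Y^M-(Y^S)^M)\|\le\sum_{n=0}^{M-1}\|P_0Y^n(Y-Y^S)\|\le M\|P_5(Y-Y^S)\|+2\sum_{n=0}^{M-1}T_n .$$
By (7) and admissibility,
$$e(Y^M,r)\le100M^6\varepsilon(1+M^A\bar\kappa)\le\tfrac12(1+M^A\bar\kappa)(36\ell/r)^A .$$
Part (a) follows from $\bar\kappa\le1$. The bound required in (b) follows when $2r\ge\ell$. When $2r<\ell$, it follows from $e\le3$. ∎

By (H1), $\ell_A(B_E)\le C$ for each $A$. So Lemma 4(a) gives, for every admissible pair,
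$$\ell_A(B_E^t)\le Ct^2\qquad(t=M^k,\ k\ge0). \tag{9}$$

**Lemma 5.** Let $Y=f(H)$ be a self-adjoint contraction with $f$ smooth. If $A\ge3$ and $\ell_A(Y)\le\ell\le r$, then
$$\mathbb E\|\chi_{Q_r(x)}[X_j,Y]\|\le250\sqrt{\ell r}.$$

*Proof.* Put $\rho=\sqrt{\ell r}$. Let $S_a=1_{[a\rho,(a+1)\rho)}(X_j)$ and $\tilde X=\sum_aa\rho S_a$. Then $\|[X_j-\tilde X,Y]\|\le2\rho$, and
$$[\tilde X,Y]=\rho\sum_nnY_{(n)},\qquad Y_{(n)}=\sum_aS_aYS_{a-n},\qquad\|Y_{(n)}\|\le1.$$
The series in $n$ converges in norm by (2). The terms with $|n|\le2$ contribute at most $6\rho$.

At most $16(r/\rho)^2$ squares $q$ of the grid $\rho\mathbb Z^2$ meet $Q_r(x)$. For $|n|\ge3$, the definition of $e$ at radius $(|n|-1)\rho/2\ge\ell$ gives
$$\mathbb E\|\chi_qY_{(n)}\|\le8(\ell/\rho)^3(|n|-1)^{-3}.$$
Since $(r/\rho)^2(\ell/\rho)^3\le1$, these terms contribute at most $256\rho\sum_{n\ge3}n(n-1)^{-3}<240\rho$. ∎

## 5. A finite-size criterion

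Fix an admissible pair $(M_0,A_0)$, depending only on $\alpha$, with
$$36\le M_0^{\alpha/100},\qquad A_0\ge300/\alpha. \tag{10}$$

**Lemma 6.** Let $(M,A)$ be admissible with $M\ge M_0$. There is $n_0$, uniform for $E$ near $\mu$, with the following property. If $\ell_A(B_E^{M^n})\le M^{\alpha n/6}$ for some $n\ge n_0$, then
$$\ell_A(B_E^{M^k})\le36^{k-n}M^{\alpha n/6}\qquad\text{for all }k\ge n.$$

*Proof.* Take $n_0$ so large that $M^{\alpha n_0/6}\ge\operatorname{diam}F$. Assume the bound for some $k\ge n$. Put $t=M^k$, $Y=B_E^t$ and $\ell=36^{k-n}M^{\alpha n/6}$. Then $\ell\le t^{\alpha/6}$.

For $\ell\le r\le t^{\alpha/5}$, replace $X_j$ by $X_j-x_j$ in the commutator. Then (1) and (5) give
$$\kappa(Y,r)\le16r\|Y\|_2\le Ct^{-\alpha/20}.$$
For $r\ge t^{\alpha/5}$, Lemma 5 gives $\kappa(Y,r)\le500\,t^{-\alpha/60}$.

Both bounds are below $M^{-A}$ if $n_0$ is large. Lemma 4(b) then gives the bound for $k+1$. ∎

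## 6. Small conductivity implies the criterion

**Proposition 7.** There is $\sigma_*>0$, depending only on $\alpha$, such that if (C) fails, then
$$\liminf_{n\to\infty}M_0^{-\alpha n/6}\,\ell_{A_0}(B_\mu^{M_0^n})=0.$$

*Proof.* Write $M=M_0$, $A=A_0$, $b=b_\mu$ and $Y_k=B_\mu^{M^k}$.

We define lengths $\lambda_k$ recursively, starting from $\lambda_0=\max\{\ell_A(Y_0),\operatorname{diam}F\}$. Call $k$ *good* if $\kappa(Y_k,r)\le M^{-A}$ for all $r\ge\lambda_k$. Put $\lambda_{k+1}=36\lambda_k$ if $k$ is good, and $\lambda_{k+1}=36M\lambda_k$ otherwise. By Lemma 4,
$$\ell_A(Y_n)\le\lambda_n=\lambda_0\,36^nM^{\#\{k<n:\ k\text{ is not good}\}}. \tag{11}$$

*Step 1: a bound on $\kappa$ that is uniform in the scale.* Fix an integer $\Lambda$ with $1000\cdot6^{-\Lambda}\le\frac12M^{-A}$. Put
$$g_i=\sum_j\|Y_i[X_j,Y_i]Y_i\|_2^2 .$$
Let $k\ge\Lambda$, $r\ge\lambda_k$, $D=Y_{k-\Lambda}$ and $K=M^\Lambda$. Then
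$$[X_j,Y_k]=\sum_{a=0}^{K-1}D^a[X_j,D]D^{K-1-a}.$$
Multiply on both sides by $\chi_{Q_r(x)}$.

By Lemma 5, each of the two extreme terms has expected norm at most $250\sqrt{\lambda_{k-\Lambda}r}\le250\cdot6^{-\Lambda}r$. By (1), each other term has expected norm at most $4r\|D[X_j,D]D\|_2$. Dividing by $r$ gives
$$\kappa(Y_k,r)\le\tfrac12M^{-A}+8M^\Lambda\sqrt{g_{k-\Lambda}}. \tag{12}$$
The cancellation of $r$ in the last term is where we use dimension two.

*Step 2: comparison with the conductivity.* Put $\eta_p=M^{-p/2}$ and
$$s_p=\eta_p^{-2}\,m(I_{\eta_p}\times I_{\eta_p})=\tfrac8\pi\,\sigma(\eta_p).$$
Let $t=M^i$. Since $|(b^t)'|\le\sqrt t$, formula (3) gives
$$g_i\le t\iint(1+u^2)^{-2t}\,dm,\qquad u=\max\{|E-\mu|,|E'-\mu|\}.$$

The region $u\le\eta_i$ contributes at most $s_i$. For $0\le p<i$, on the region $\eta_{p+1}<u\le\eta_p$, the integrand is at most $\exp(-t\eta_{p+1}^2)$. The region $u>1$ contributes $o(1)$ as $i\to\infty$, by (4). Thus
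$$g_i\le s_i+\sum_{p=0}^{i-1}M^{i-p}e^{-M^{i-p-1}}s_p+o(1). \tag{13}$$

Let $c_M=1+\sum_{q\ge1}M^{2q}e^{-M^{q-1}}$. Define $\delta$ and $\sigma_*$ by
$$8M^\Lambda\sqrt{2c_M\delta}=\tfrac12M^{-A},\qquad\sigma_*=\frac{\pi\delta}{8M}.$$
These numbers depend only on $\alpha$.

Call $i$ *quiet* if $s_p\le\delta M^{i-p}$ for all $0\le p\le i$. By (13), $g_i\le2c_M\delta$ for every large quiet $i$. By (12), $i+\Lambda$ is then good.

*Step 3: counting scales.* Call $p$ *conducting* if $s_p>\delta$. Let $N_n$ be the number of conducting indices in $[0,n)$. Since $m$ is positive,
$$s_{p-1}\ge s_p/M. \tag{14}$$

Suppose $i<n$ is not quiet. Choose $p\le i$ with $s_p>\delta M^{i-p}$. By (14), every nonnegative index in $[2p-i,p]$ is conducting. Let $[a,a']$ be the maximal interval of conducting indices in $[0,n)$ that contains $p$.

- If $2p-i\ge0$, then $a\le2p-i$. Hence $a\le i\le2a'-a$.
- If $2p-i<0$, then $a=0$ and $s_0>\delta M^{i-2p}$. Hence $i\le2a'+C$.

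Summing over the maximal intervals, at most $2N_n+C$ indices below $n$ are not quiet. By Step 2, (10) and (11),
$$\ell_A(Y_n)\le C\,M^{\alpha n/100+2N_n}. \tag{15}$$

If $p\ge1$ is conducting, positivity of $m$ gives $\sigma(\eta)\ge\pi s_p/(8M)>\sigma_*$ on $[\eta_p,\eta_{p-1}]$. These intervals all have the same logarithmic length. So if (C) fails, then $N_n\le\alpha n/20$ for infinitely many $n$.

For those $n$, (15) gives $\ell_A(Y_n)\le CM^{0.11\,\alpha n}$. Since $0.11<1/6$, the proposition follows. ∎

## 7. Proof of Theorem 1

### Failure of (C) implies (L)

*Step 1: nearby energies.* By Proposition 7, choose $n\ge n_0$ such that $t=M_0^n$ satisfies
$$\ell_{A_0}(B_\mu^t)\le\ell:=\tfrac12t^{\alpha/6}.$$
By (9) with exponent $A_0+1$, there is $r_1$ such that $e(B_E^t,r)\le(\ell/r)^{A_0}$ for all $r\ge r_1$ and all $E$ near $\mu$.

For $r\le r_1$, use
$$|e(B_E^t,r)-e(B_\mu^t,r)|\le3t\sup_\omega\|B_E-B_\mu\|.$$
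The right side is at most $(\ell/r_1)^{A_0}$ for $E$ in a small compact interval $U$ centred at $\mu$. Hence $\ell_{A_0}(B_E^t)\le2\ell$ on $U$. Lemma 6 and (9) now give
$$\sup_{E\in U}\ell_A(B_E^{M^k})\le C\,36^k\qquad\text{for all }k\ge0, \tag{16}$$
for the pair $(M,A)=(M_0,A_0)$.

*Step 2: improving the exponents.* Suppose (16) holds for $(M_0,A)$ with $A\ge A_0$. Let $t=M_0^k$ and $E\in U$.

For $r\le t^3$, (16) gives $r^{A+1}e(B_E^t,r)\le Ct^{3+A\alpha/100}$. For $r\ge t^3$, (9) with exponent $3(A+1)$ gives $r^{A+1}e(B_E^t,r)\le C$. By (10),
$$\ell_{A+1}(B_E^t)\le Ct^{\alpha/50}.$$
Lemma 6 then gives (16) for $(M_0,A+1)$. By induction, it holds for every $A\ge A_0$.

Next let $M=M_0^q$ for an integer $q\ge1$, and let $A\ge A_0$ be admissible for $M$. We have just shown that $\ell_A(B_E^{M^n})\le CM^{\alpha n/100}$. Lemma 6 gives (16) for $(M,A)$ as well. Thus
$$\sup_{E\in U}\ell_A(B_E^t)\le Ct^{\alpha/(100q)}\qquad(t=M^k). \tag{17}$$

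*Step 3: dynamical localization.* Let $r=|x-y|/10$ be large. Choose $t=M^k$ with $r^{50q/\alpha}\le t<Mr^{50q/\alpha}$. By (17),
$$e(B_E^t,r)+e(B_E^t,2r)\le Cr^{-A/2}\qquad(E\in U).$$

Partition $U$ into equal intervals $I$ of length between $\frac12t^{-1/2}$ and $t^{-1/2}$. Let $E_I$ be their midpoints and put $Y_I=B_{E_I}^t$. Since $b_{E_I}^{2t}\ge\frac12$ on $I$,
$$\sup_{|f|\le1}\|\chi_xf(H)1_U(H)\chi_y\|\le\sum_I\|\chi_x1_I(H)\|\,\|\chi_y1_I(H)\|\le4\sum_I\|\chi_xY_I^2\|\,\|\chi_yY_I^2\|.$$

Fix $I$ and put $w_x=\|\chi_{Q_{2r}(x)}Y_I\|\le1$. Then
$$\|\chi_xY_I^2\|\le w_x^2+\|\chi_{Q_r(x)}Y_I\chi_{Q_{2r}(x)^c}\|.$$
Apply (6) to $w_x^2$ and $w_y^2$ with $S=Q_{4r}(x)$. The complement of $S$ contains $Q_{4r}(y)$. Together with (1), this gives
$$\mathbb E\big(\|\chi_xY_I^2\|\,\|\chi_yY_I^2\|\big)\le Cr^4\|Y_I\|_2^4+Cr^{-A/2}.$$

We also have
$$\sum_Ib_{E_I}(\lambda)^{2t}\le Cb_\mu(\lambda)\sum_I\big(1+t(\lambda-E_I)^2\big)^{-1}\le Cb_\mu(\lambda).$$
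So $\sum_I\|Y_I\|_2^2\le C$. By (5),
$$\mathbb E\sup_{|f|\le1}\|\chi_xf(H)1_U(H)\chi_y\|\le Cr^4t^{-\alpha/2}+C\sqrt t\,r^{-A/2}\le Cr^{4-25q},$$
provided $A$ is large in terms of $q$ and $\alpha$. Since $q$ is arbitrary, this is the bound in (L).

### Consequences of (L)

Taking $f(E)=e^{-i\tau E}$, the RAGE theorem gives pure point spectrum in $U$.

Suppose $|f|\le1$ and $f$ is supported in a fixed bounded interval. By (H1), the trace norm of $\chi_xf(H)\chi_y$ is bounded. Hence
$$\|\chi_xf(H)\chi_y\|_{\rm HS}^2\le C\|\chi_xf(H)\chi_y\|. \tag{18}$$

For covariant $W$,
$$\|[X_j,W]\|_2^2\le C\sum_{\gamma\in\Gamma}\langle\gamma\rangle^2\,\mathbb E\|\chi_FW\chi_{F+\gamma}\|_{\rm HS}^2 .$$
Dominated convergence therefore gives the following fact.

**(D)** If $\|W_n\|_2\to0$ and $\mathbb E\|\chi_xW_n\chi_y\|_{\rm HS}^2\le C\langle x-y\rangle^{-5}$ uniformly in $n$, then $\|[X_j,W_n]\|_2\to0$.

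Choose $\phi\in C_c^\infty(\mathbb R)$ with $\phi(s)=s$ on $[-1,1]$, and put $W_\eta=\phi((H-\mu)/\eta)$. By (H2), $\|W_\eta\|_2\to0$. The decay required in (D) follows from (L) and (18). By (3),
$$\sigma(\eta)\le\frac\pi8\sum_j\|[X_j,W_\eta]\|_2^2\longrightarrow0 .$$
In particular, (L) excludes (C). ∎

## 8. Proofs of Theorem 2 and Corollary 3

We use two known facts.

1. For models (A) and (B), if $\mathbb E\|\chi_x\mathsf P\chi_y\|_{\rm HS}^2$ decays faster than every power of $|x-y|$, then $\sigma_H\in\mathbb Z$. See [BES, AG, PRR] for the lattice and [GKS2] for the continuum.
2. In model (B) with $v<\beta$, the Hall conductance at energy $2n\beta$ has absolute value $n$, for every $n\ge0$ [GKS1].

As in those works, we combine integrality with continuity.

*Proof of Theorem 2.* Statement (C) fails at $\theta=0,1$ by Theorem 1. Suppose it fails for every $\theta$, and fix $\theta_0\in[0,1]$.

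Step 1 of Section 7 used only the uniform bound (9) and closeness of the operators $B$ in norm. It therefore applies to all $(E,\theta)$ near $(\mu,\theta_0)$. The later steps preserve uniformity. So (L) holds near $\theta_0$ with a common interval $U$ and common constants.

Choose $g\in C_c^\infty(\mathbb R)$ with $0\le g\le1$. Let it equal $1$ from the bottom of the spectra up to $\mu$, and vanish above $\mu+\epsilon\in U$. Then $\mathsf P^\theta-g(H^\theta)$ is a function of $H^\theta$ supported in $U$. By (2), (L) and (18),
$$\mathbb E\|\chi_x\mathsf P^\theta\chi_y\|_{\rm HS}^2\le C_N\langle x-y\rangle^{-N},$$
uniformly near $\theta_0$. Thus $\sigma_H(\theta)$ is a well-defined integer.

By (H2), $\|\mathsf P^\theta-g(H^\theta)\|_2^2\le C\epsilon^\alpha$. For fixed $\epsilon$,
$$\|g(H^\theta)-g(H^{\theta_0})\|_2^2\le\|g(H^\theta)-g(H^{\theta_0})\|\;\mathcal T\big(g(H^\theta)+g(H^{\theta_0})\big)\longrightarrow0$$
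as $\theta\to\theta_0$. Since $\epsilon$ is arbitrary, $\mathsf P^\theta\to\mathsf P^{\theta_0}$ in $L^2(\mathcal T)$. By (D), the commutators $[X_j,\mathsf P^\theta]$ converge in $L^2(\mathcal T)$ too.

Moreover, $(\mathsf P^\theta-\mathsf P^{\theta_0})W\to0$ in $L^2(\mathcal T)$ for every $W\in L^2(\mathcal T)$. This is clear for bounded $W$, and such $W$ are dense. Hence $\sigma_H(\theta)$ is continuous at $\theta_0$.

A continuous integer-valued function on $[0,1]$ is constant. This contradicts the hypothesis.

For the Landau bands, let the Fermi energy run from $2(n-1)\beta$ to $2n\beta$. The Hall conductance changes, so (C) holds at some intermediate energy. That energy lies in the band, because (L) holds outside the spectrum. ∎

*Proof of Corollary 3.* For part 1, restrict the nonnegative integrands to $I_\eta\times I_\eta$. By (3),
$$\sigma^G(\eta)\ge\frac{m(I_\eta\times I_\eta)}{8\pi\eta^2}=\frac{\sigma(\eta)}{\pi^2}.$$
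Both choices of $f$ decrease with slope at least $1/(6\eta)$ on $I_\eta$. Hence
$$\sigma^K(\eta)\ge\frac{m(I_\eta\times I_\eta)}{60\eta^2}\ge\frac{\sigma(\eta)}{25}.$$

For part 2, let $G\in SL_2(\mathbb R)$, and replace $X$ by $GX$ and $\Gamma$ by $G\Gamma$. This preserves $\mathcal T$, (H1), (H2) and the failure of (L). It changes the conductivity matrix to $G\sigma G^{\mathsf T}$.

Since $\sigma_*$ depends only on $\alpha$, Theorem 1 gives $\frac12\operatorname{tr}(G\sigma^{\rm dc}G^{\mathsf T})\ge\sigma_*$. The infimum of the left side over $G$ is $\sqrt{\det\sigma^{\rm dc}}$. ∎
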